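\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{mathpazo}
\usepackage{amssymb}
\usepackage{microtype}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\MCG}{\operatorname{MCG}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pc}{\operatorname{Pc}}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Surjections onto Mapping Class Groups]{Coxeter Groups and Cubulated Hyperbolic Groups Surject onto Mapping Class Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a Coxeter group $W$ of finite rank, we prove that there is an epimorphism
\[
W\twoheadrightarrow\MCG(\Sigma_g)
\]
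for some $g\ge3$ if and only if $W$ is not virtually abelian. In that case there is one for every large $g$ in an arithmetic progression. This answers a question of Brendle and Farb on relations among involution generators. The same conclusion holds for every non-elementary cubulated hyperbolic group, and hence for every closed hyperbolic $3$-manifold group. Every group of deficiency at least two surjects onto $\MCG(\Sigma_g)$ for all large $g$.
\end{abstract}

\maketitle

\section{Introduction}

If a group $G$ is generated by distinct involutions $s_1,\ldots,s_r$, the \emph{Coxeter matrix} of this generating set records the order $m_{ij}$ of each product $s_is_j$. It exhibits $G$ as a quotient of the Coxeter group
\[
W=\bigl\langle s_1,\ldots,s_r\bigm| (s_is_j)^{m_{ij}}=1\bigr\rangle .
\]
Write $\MCG(\Sigma_g)$ for the orientation-preserving mapping class group of the closed oriented surface of genus $g$. Brendle and Farb generated this group by six involutions for $g\ge3$. They asked how many involutions are needed, and what kind of Coxeter groups arise in this way \cite[Section~4]{BF}. The first question is settled. Three involutions suffice for $g\ge8$ by Korkmaz \cite{Korkmaz}, for $g\ge6$ by Y{\i}ld{\i}z \cite{Yildiz}, and for $g=4,5$ by Guo (see \cite{GS}). Guo and Sun showed that the minimum in genus three is four \cite{GS}. Lanier obtained small generating sets consisting of elements of other fixed orders \cite{Lanier}. These results prescribe the orders of the generators but no relations between them. In this paper, we answer the second question, as part of a theorem on a much larger class of groups.

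\begin{theorem}\label{thm:main}
Let $\Gamma$ be one of the following:
\begin{enumerate}
\item[(a)] an irreducible Coxeter group of finite rank that is neither finite nor affine;
\item[(b)] an acylindrically hyperbolic group acting properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex $X$, with $X/\Gamma_0$ special for some torsion-free subgroup $\Gamma_0$ of finite index.
\end{enumerate}
There is an integer $N\ge1$ such that, for every sufficiently large $g\equiv1\pmod N$, there is an epimorphism
\[
\Phi:\Gamma\twoheadrightarrow\MCG(\Sigma_g)
\]
that lifts to a homomorphism $\Gamma\to\Diff^+(\Sigma_g)$. If $\Gamma$ has no nontrivial finite normal subgroup, which is automatic in case \textup{(a)}, then $N$ and $\Phi$ can be chosen so that $\Phi$ is injective on any prescribed finite subset of $\Gamma$.
\end{theorem}

\begin{remark}\label{rem:congruence}
The congruence condition cannot be dropped. The Coxeter group $E_{10}$ contains the symmetric group $S_{10}$ as a parabolic subgroup. A homomorphism that is not injective on $S_{10}$ identifies two adjacent generators, hence all of them. Thus an epimorphism onto $\MCG(\Sigma_g)$, $g\ge3$, embeds $(\Z/3)^3$ and $(\Z/5)^2$. Nielsen realization and the Riemann--Hurwitz formula then force $g\equiv1\pmod{45}$. We do not determine the exact set of genera for a given group.
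\end{remark}

\begin{corollary}\label{cor:Coxeter}
A Coxeter group of finite rank surjects onto $\MCG(\Sigma_g)$ for some $g\ge3$ if and only if it is not virtually abelian. If $(m_{ij})$ is an irreducible Coxeter matrix of neither finite nor affine type, then for all large $g$ in an arithmetic progression, $\MCG(\Sigma_g)$ is generated by involutions $s_i$ such that $s_is_j$ has order exactly $m_{ij}$ whenever $m_{ij}<\infty$.
\end{corollary}

\begin{corollary}\label{cor:hyperbolic}
Every non-elementary hyperbolic group that acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex surjects onto $\MCG(\Sigma_g)$ for all large $g$ in an arithmetic progression. In particular, for such $g$, a given closed hyperbolic $3$-manifold is the base of a flat $\Sigma_g$-bundle with monodromy group $\MCG(\Sigma_g)$.
\end{corollary}

When the relations are few, the method reaches every large genus.

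\begin{theorem}\label{thm:deficiency}
Every group with a finite presentation having at least two more generators than relators surjects onto $\MCG(\Sigma_g)$ for all sufficiently large $g$.
\end{theorem}

The groups in Theorem~\ref{thm:deficiency} and in case (a) have finite-index subgroups that map onto a free group of rank two \cite{BP,MV}. Such a subgroup maps onto every $\MCG(\Sigma_g)$, since two elements generate the latter \cite{Wajnryb}. The difficulty is to define the map on the whole group, which in Theorem~\ref{thm:main} may be perfect and may have no splitting. For alternating quotients of Fuchsian groups, the corresponding problem was Higman's conjecture, proved by Everitt \cite{Everitt}. The closest construction for mapping class groups is due to Bridson \cite{Bridson}, who embedded virtually special groups in them by letting a finite group permute disjoint subsurfaces. The resulting subgroups are reducible.

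The proof of Theorem~\ref{thm:main} lets most of these subsurfaces overlap. We find a subsurface that misses a prescribed small set of its translates under a finite group, while the mapping class groups of all the translates generate $\MCG(\Sigma_g)$. A finitely supported cocycle on a cover of a presentation complex of $\Gamma$ then gives a homomorphism to a wreath product. Finite presentability means that only a few of the commutation relations of the wreath product are needed, and the subsurface supplies them. The cover is obtained from a quotient of $\Gamma$ in which a hyperplane stabilizer becomes finite. Section~2 lists the known results that we use, Section~3 builds the subsurface, Section~4 proves the criterion for surjectivity, and Section~5 verifies its hypothesis.

Several steps adapt familiar ideas. Lifting to a truncated wreath product is standard in the study of finitely presented groups; see \cite{Cornulier,GT}. Isolating one coordinate by commutators goes back to B.~H. and H.~Neumann \cite{NN}. Lemma~\ref{lem:labels} is an instance of the normal generation argument of Lanier and Margalit \cite{LM}. Lemma~\ref{lem:Magnus} uses the partially commutative Magnus expansion \cite{DK} in the manner of Golod, and plays the part that Dehn filling plays in \cite{Agol}. The criterion itself, Theorem~\ref{thm:criterion}, involves no cube complex and may apply to other groups.

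\section{Surface and Coxeter-group input}

Four known results are needed. The first concerns a \emph{chain}, that is, a sequence of simple closed curves in which consecutive curves cross once and all other pairs are disjoint. Mapping classes fix the boundary pointwise, and $T_c$ is the Dehn twist about $c$.

\begin{lemma}[Humphries generators]\label{lem:Humphries}
Let $R$ be a regular neighborhood of a chain $c_1,\ldots,c_m$ with $m\ge6$, and let $c_0$ be a boundary component of a neighborhood of $c_1\cup c_2\cup c_3$. Then $\MCG(R)$ is perfect and is generated by $T_{c_0},\ldots,T_{c_m}$.
\end{lemma}

See \cite[Sections~4.4 and~5.1]{FM} and \cite{LP}. The surface $R$ has genus $\lfloor m/2\rfloor$, with one boundary component if $m$ is even and two if $m$ is odd. The curve $c_0$ crosses $c_4$ once and misses the other $c_i$.

For a finite graph $\Lambda$, let $C=C_\Lambda$ be the right-angled Coxeter group in which adjacent vertices commute. It is \emph{irreducible} if $\Lambda$ is not a join. Its \emph{parabolic subgroups} are the conjugates of the subgroups $C_\Delta$, $\Delta\subseteq\Lambda$. Its Davis complex $\mathcal D_\Lambda$ is a $\mathrm{CAT}(0)$ cube complex on which $C\rtimes\Aut(\Lambda)$ acts.

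\begin{lemma}\label{lem:parabolic}
Parabolic subgroups of $C$ satisfy the descending chain condition, and each subgroup $H$ lies in a smallest parabolic subgroup $\Pc(H)$. The normalizer of $C_\Delta$ is $C_\Delta\times C_{\Delta^\perp}$, where $\Delta^\perp$ consists of the vertices adjacent to all of $\Delta$. If $C$ is infinite and irreducible and $\Pc(H)=C$, then some element of $H$ lies in no proper parabolic subgroup.
\end{lemma}

The first two assertions are in \cite[Section~3]{AM}. For the last, \cite[Corollary~2.17]{CM} gives an element of $H$ whose parabolic closure has finite index in $C$, and proper parabolic subgroups of $C$ have infinite index.

In case (a) of Theorem~\ref{thm:main}, let $X$ be the Niblo--Reeves cube complex \cite{NR}. The group $\Gamma$ acts properly on $X$. Hyperplanes correspond to reflections, and two distinct hyperplanes cross exactly when their reflections generate a finite group. By \cite{HW10}, the quotient $X/\Gamma_0$ is special for some torsion-free $\Gamma_0$ of finite index, and it has finitely many hyperplanes. In both cases we may take $\Gamma_0$ normal in $\Gamma$.

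\begin{lemma}[Haglund--Wise]\label{lem:HW}
In both cases there are a finite graph $\Lambda$, a homomorphism $\iota:\Gamma\to C_\Lambda\rtimes\Aut(\Lambda)$ that maps $\Gamma_0$ injectively into $C_\Lambda$, and an $\iota$-equivariant embedding of the cubical subdivision $X'$ of $X$ as a convex subcomplex of $\mathcal D_\Lambda$.
\end{lemma}

This is the equivariant form of the construction in \cite{HW08}. The vertices of $\Lambda$ are the $\Gamma_0$-orbits of hyperplanes of $X'$, adjacent when they have crossing representatives. They label the edges of $X'$. Specialness says that the edges at a vertex have distinct labels, and that two of them span a square when their labels are adjacent. Reading labels along paths from a base vertex $x_0$ therefore defines a local isometry $X'\to\mathcal D_\Lambda$. The element $\iota(\gamma)$ consists of the word read from $x_0$ to $\gamma x_0$ and the permutation of labels induced by $\gamma$.

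The last ingredient rules out product behavior.

\begin{lemma}\label{lem:nonproduct}
In case \textup{(a)}, the image of $\Gamma$ in the orthogonal group of the Tits form modulo its radical is Zariski dense \cite{BH}, and every finite-index subgroup of $\Gamma$ has trivial center \cite{Qi}. In case \textup{(b)}, every finite-index subgroup has finite center \cite{Osin}, and $\Gamma$ contains a Morse element \cite{Sisto}, so it is not quasi-isometric to a product of two unbounded geodesic spaces.
\end{lemma}

An element of a finite normal subgroup is central in a subgroup of finite index. Hence in case (a) the group $\Gamma$ has no nontrivial finite normal subgroup.

\section{A generating subsurface}

We first record how to enlarge a subsurface by one band. All surfaces are oriented.

\begin{lemma}\label{lem:band}
Let $R\subset R'$ be compact connected surfaces, with $R$ of genus at least three. Let $c\subset R'$ be a simple closed curve meeting $R$ in a single nonseparating arc.
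\begin{enumerate}
\item Suppose that $R'$ is the union of $R$ and a band, which $c$ traverses once. Suppose also that $\partial R$ is connected, or has two components joined by the band. Then $\MCG(R)$ and $T_c$ generate $\MCG(R')$.
\item Suppose that $R'$ is obtained by joining $R$ to a disjoint connected surface $R''$ by a band, and that $\partial R$ and $\partial R''$ are connected. If $c$ meets $R''$ in a single nonseparating arc, then $\MCG(R)$, $\MCG(R'')$ and $T_c$ generate $\MCG(R')$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the change of coordinates principle, $R$ is a regular neighborhood of a chain $c_1,\ldots,c_m$ such that $c$ crosses $c_m$ once and misses the other curves. In (1), $R'$ is a regular neighborhood of the chain $c_1,\ldots,c_m,c$. In (2), choose similarly a chain $c'_1,\ldots,c'_{2h}$ filling $R''$ such that $c$ crosses only $c'_1$, once. A neighborhood of the chain $c_1,\ldots,c_m,c,c'_1,\ldots,c'_{2h-1}$ has connected boundary and the same genus as $R'$, so it is isotopic to $R'$. In both cases $c_0\subset R$, and Lemma~\ref{lem:Humphries} applies.
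\end{proof}

\begin{lemma}\label{lem:surface}
Let a finite group $Q$ act faithfully on $\Sigma_{g_0}$ by orientation-preserving diffeomorphisms. Let $B=B^{-1}\subset Q$ contain $1$ and satisfy $3|B|<|Q|$. For every sufficiently large $g\equiv g_0\pmod{|Q|}$ there are an orientation-preserving action of $Q$ on $\Sigma_g$ and a connected subsurface $S$ with one boundary component such that
\begin{enumerate}
\item $S\cap bS=\varnothing$ for every $b\in B\setminus\{1\}$;
\item the $Q$-conjugates of the image of $\MCG(S)$ generate $\MCG(\Sigma_g)$.
\end{enumerate}
The genus of $S$ tends to infinity with $g$.
\end{lemma}

\begin{proof}
\emph{The graph.} In $\Sigma_{g_0}/Q$ choose a graph with one vertex, avoiding the branch points, whose faces are disks with at most one branch point each. For each $x\in Q$, add a handle to the quotient near the vertex, together with two loops dual to each other on that handle. Extend the branched covering by giving these loops monodromy $x$ and $1$. This is possible because the two elements commute. Here and below, each handle added to the quotient raises the genus of the cover by $|Q|$.

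The preimage of the graph is a graph $\mathcal G$ with disk faces. Its vertex set is identified with $Q$, and any two vertices are joined by an edge. Thicken $\mathcal G$ to an invariant surface $\mathcal N$, made of a disk $D_v$ for each vertex and a band for each edge. For $v\ne1$ choose an edge $t_v$ from $1$ to $v$. These edges form a spanning tree.

Assign a closed edge path $p_e$ to each edge $e$ as follows. If $e$ is in the tree, $p_e$ runs along $e$ and back. Otherwise $p_e$ runs once along $e$ and is closed up by the shortest route through $1$ in the tree. In either case $p_e$ visits at most three vertices. Since $3|B|<|Q|$, some translate $q_ep_e$ visits no vertex of $B$.

\emph{The subsurface.} Let $\gamma_e$ be an immersed curve in $\mathcal N$ following $q_ep_e$. Let $\eta_e$ be an arc that starts on $\partial D_1$, runs along one band into a disk visited by $\gamma_e$, and ends on $\gamma_e$. Arrange that the images of all these curves and arcs in $\mathcal N/Q$ are disjoint in the bands, and cross only in transverse double points inside the vertex disk.

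Remove each crossing by adding a handle to the vertex disk of $\mathcal N/Q$ and running one strand over it. For each passage of each $\gamma_e$ through that disk, add a further handle and run that strand, and no other, over it. The belt curve of such a handle crosses $\gamma_e$ once. Finally, add any number of handles away from all strands. Lifting everything, we obtain an action of $Q$ on $\Sigma_g$ for every large $g\equiv g_0\pmod{|Q|}$. Each $D_v$ has become a surface $S_v$ with one boundary component, whose genus grows with $g$. We keep the names $\mathcal N$, $\gamma_e$ and $\eta_e$.

For each $e$ choose one belt curve $\beta_e$ crossing $\gamma_e$, and put
\[
Z=\bigcup_e(\gamma_e\cup\beta_e\cup\eta_e).
\]
Let $S$ be a thin neighborhood of $S_1\cup Z$. It is a boundary connected sum of $S_1$ and some one-holed tori, so its boundary is connected. The translates of $Z$ are pairwise disjoint, since $Z$ embeds in the quotient. So are the translates of $S_1$. Moreover $Z$ misses $S_b$ for $b\in B\setminus\{1\}$. As $B$ is symmetric, (1) follows.

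\emph{Generation.} Let $G$ be the group generated in (2). It contains the image of every $\MCG(S_v)$, and the twist about every curve $\delta_e=q_e^{-1}\gamma_e$. The curve $\delta_e$ follows $p_e$. Each of its arcs in a surface $S_v$ crosses a belt curve once, and that belt curve misses the rest of $\delta_e$.

Start with $R=S_1$. Using Lemma~\ref{lem:band}(2) and the curves $\delta_{t_v}$, add the tree bands and the surfaces $S_v$ one at a time. This gives a subsurface $R$ with connected boundary that contains all the $S_v$ and all the tree bands, and for which $G$ contains the image of $\MCG(R)$.

The surface $\mathcal N$ has genus $g$. If $R$ has smaller genus, the ends of two of the remaining bands are linked along $\partial R$, because attaching pairwise unlinked bands does not change the genus. Attach these two bands in turn, applying Lemma~\ref{lem:band}(1) to their curves $\delta_e$. The boundary is again connected and the genus has increased by one. We eventually reach genus $g$. Then the complement of $R$ is a disk, and $G=\MCG(\Sigma_g)$.
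\end{proof}

\section{The cohomological criterion}

Let $\Gamma$ be finitely presented, with finite generating set $\mathcal X$, and let $Q=\Gamma/K$ be a quotient. Write $\bar\gamma$ for the image of $\gamma$ in $Q$. Let $Y$ be the cover of the presentation complex with fundamental group $K$. Its vertex set is $Q$, which acts freely on the left, and $d$ denotes the path metric on its $1$-skeleton.

\begin{theorem}\label{thm:criterion}
Suppose that $Q$ is residually finite, and is either one-ended or infinite cyclic. Suppose that $Y$ carries a finitely supported integral $1$-cocycle $\omega$ with $[\omega]\ne0$ in $H^1(Y;\Z)$. Then $Q$ has a finite normal subgroup $M$ with the following property.

For every finite set $E\subset\Gamma$ whose image misses $M$, there is a finite quotient $\overline Q$ of $Q$ such that, whenever $\overline Q$ acts faithfully on $\Sigma_{g_0}$ preserving orientation, every sufficiently large $g\equiv g_0\pmod{|\overline Q|}$ admits an epimorphism $\Gamma\to\MCG(\Sigma_g)$ that lifts to $\Diff^+(\Sigma_g)$ and whose kernel misses $E$.
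\end{theorem}

If $Q$ is one-ended, a function on the vertices of $Y$ with finitely supported coboundary is constant outside a finite set. In that case $\omega$ exists precisely when
\begin{equation}\label{eq:H1}
H^1(\Gamma;\Z Q)=H^1_c(Y;\Z)\ne0 .
\end{equation}

We begin by normalizing $\omega$. Put
\[
L=\{l\in Q:l[\omega]=\pm[\omega]\},\qquad L^+=\{l\in Q:l[\omega]=[\omega]\}.
\]

\begin{lemma}\label{lem:normalize}
After dividing $Q$ by a finite normal subgroup $M$ and changing $\omega$, we may assume the following.
\begin{enumerate}
\item There is a loop $\lambda$ with $\omega(\lambda)=1$.
\item The group $L$ is finite, and the conjugates of $L^+$ have trivial intersection.
\item For $l\in L$ one has $l\omega=\pm\omega+\delta u_l$ with $u_l$ finitely supported.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a loop on which $\omega$ is nonzero. For $l\in L$ the support of $l\omega$ meets this loop, so $L$ is finite. Let $M$ be the group of elements fixing every translate of $[\omega]$. It is the intersection of the conjugates of $L^+$. Push $\omega$ forward to $Y/M$ by summing over fibers. The resulting class pulls back to $|M|[\omega]$. It is therefore nonzero, and no nontrivial element of $Q/M$ fixes all its translates. The group $Q/M$ is again residually finite, and one-ended or infinite cyclic. This gives (2).

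Let $p\Z$, $p>0$, be the set of values of $\omega$ on loops. Then $\omega\equiv\delta u\pmod p$ for a function $u:Q\to\{0,\ldots,p-1\}$, and $\delta u$ vanishes wherever $\omega$ does. Replacing $\omega$ by $(\omega-\delta u)/p$ gives (1) and does not change $L$ or $L^+$. Assertion (3) follows from one-endedness, or from $L=1$ when $Q=\Z$.
\end{proof}

If $q\notin L$, then $[\omega]$ and $q[\omega]$ are epimorphisms $H_1(Y)\to\Z$ that do not agree up to sign. Hence there is a loop $\mu_q$ with
\begin{equation}\label{eq:mu}
\omega(\mu_q)>0,\qquad (q\omega)(\mu_q)=0.
\end{equation}
We take $\mu_q=\lambda$ for all but finitely many $q$, and put $n=\max_q\omega(\mu_q)$.

Let $U$ be the subcomplex spanned by the vertices at distance at most $R$ from $1$. Choose $R\ge1$ so large that $U$ contains $\lambda$, every $\mu_q$, and every closed cell that meets the support of $l\omega$ or of $u_l$ for some $l\in L$. We place copies of $U$ so that the configuration has no symmetry.

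\begin{lemma}\label{lem:positions}
For $r=4|L^+|$ there are $z_1,\ldots,z_r\in Q$, none in $U$, such that
\begin{enumerate}
\item the distances $d(z_i,z_j)$, $i<j$, exceed $4R$ and differ pairwise by more than $4R$;
\item for each $a\in\{1,2,3,4\}$, the subgroups $z_jL^+z_j^{-1}$ with $j\equiv a\pmod4$ have trivial intersection.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:normalize}(2), there is $\rho$ such that each $l\in L^+\setminus\{1\}$ satisfies $u^{-1}lu\notin L^+$ for some $u$ with $d(1,u)\le\rho$. Consequently, for any $q\ne1$ and any $y\in Q$, there is $z$ with $d(y,z)\le\rho$ and $q\notin zL^+z^{-1}$.

Fix $\Theta>4R+4\rho$. Let $y_j$ be the vertex at distance $2^j\Theta$ along a geodesic ray from $1$. In each residue class choose the $z_j$ successively within $\rho$ of $y_j$, making the intersection in (2) strictly smaller at each step until it is trivial. There are $|L^+|$ steps available, which is enough. The distances $d(z_i,z_j)$ lie within $2\rho$ of the distinct positive multiples $(2^j-2^i)\Theta$ of $\Theta$, which gives (1).
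\end{proof}

Let $F$ be the free group on $x_1,\ldots,x_r$. For an oriented edge $e$ of $Y$ and $q\in Q$, put
\[
\alpha_q(e)=\prod_{j=1}^r x_j^{(qz_j\omega)(e)}.
\]
The sets $qz_jU$ are disjoint, so at most one factor is nontrivial. Extend $\alpha_q$ multiplicatively to edge paths. A $2$-cell meeting the support of $qz_j\omega$ lies in $qz_jU$, so $\alpha_q$ is trivial on the boundary of every $2$-cell. Thus $\alpha_q$ defines a homomorphism $\varphi_q:K\to F$ on loops based at $1$.

Let $p_\gamma$ be a path from $1$ that spells $\gamma\in\Gamma$. Since $\alpha_q(\bar\gamma p)=\alpha_{\bar\gamma^{-1}q}(p)$, the formula
\begin{equation}\label{eq:theta}
\theta(\gamma)=\bigl((\alpha_q(p_\gamma))_{q\in Q},\ \bar\gamma\bigr)
\end{equation}
defines a homomorphism from $\Gamma$ to the restricted wreath product $F\wr Q$.

We next choose images for the $x_j$. Let $P$ be the mapping class group of a surface of genus $h\ge n+3$ with one boundary component. In the notation of Lemma~\ref{lem:Humphries}, write $T_i=T_{c_i}$ and $\sigma=T_1T_2\cdots T_{2h}$, and put
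\[
f_1=\sigma,\qquad f_2=\sigma T_1,\qquad f_3=\sigma T_0,\qquad f_4=f_1f_2.
\]
Define $\pi:F\to P$ by $\pi(x_j)=f_a$ for $j\equiv a\pmod4$.

\begin{lemma}\label{lem:labels}
The map $\pi$ is onto. Each element $f_a^m$ with $1\le m\le n$ normally generates $P$, and so does $f_1^{-1}f_2^{-1}f_1f_2$.
\end{lemma}

\begin{proof}
The braid relations give $\sigma T_i\sigma^{-1}=T_{i+1}$ for $1\le i<2h$. Hence $\pi$ is onto.

Two elements that commute and satisfy the braid relation are equal. It follows that a quotient of $P$ which identifies $T_i$ with $T_{i+1}$ for some $i\ge1$ identifies all the generators $T_0,\ldots,T_{2h}$. Such a quotient is trivial, since $P$ is perfect. The element $f_1^{-1}f_2^{-1}f_1f_2$ is conjugate to $T_1^{-1}T_2$, so it normally generates. The element $f_a^m$ conjugates $T_5$ to $T_{5+m}$ or $T_{5+2m}$. In the quotient by $f_a^m$, the twist $T_4$ therefore commutes with $T_5$, and so equals it.
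\end{proof}

The point of the next two lemmas is that the elements of $K$ they produce do not depend on the genus $h$.

\begin{lemma}\label{lem:separate}
The homomorphism $\varphi_1$ is onto. For each $q\ne1$ there is $k_q\in K$ such that, for every $h\ge n+3$, one has $\pi\varphi_q(k_q)=1$, while $\pi\varphi_1(k_q)$ normally generates $P$.
\end{lemma}

\begin{proof}
Take a path from $1$ to $z_j\lambda$. After each edge $e$ with $\alpha_1(e)=x_i^m\ne1$, insert a detour inside $z_iU$ that goes to $z_i\lambda$, winds around it $-m$ times, and returns by the same route. The new path has trivial $\alpha_1$. Using it to base the loop $z_j\lambda$ gives an element of $K$ that $\varphi_1$ sends to $x_j$. Thus $\varphi_1$ is onto.

Fix $q\ne1$. By Lemma~\ref{lem:positions}(1), each $z_jU$ meets at most one of the sets $qz_iU$. Suppose that some $z_jU$ meets none. Let $k_q$ be the loop $z_j\lambda$, based by any path. Then $\varphi_q(k_q)=1$ and $\varphi_1(k_q)$ is conjugate to $x_j$, so Lemma~\ref{lem:labels} applies.

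Otherwise $z_jU$ meets $qz_{\tau(j)}U$ for a unique index $\tau(j)$, and
\[
\bigl|d(z_i,z_j)-d(z_{\tau(i)},z_{\tau(j)})\bigr|\le4R .
\]
Lemma~\ref{lem:positions}(1) gives $\{\tau(i),\tau(j)\}=\{i,j\}$ for all $i\ne j$. As $r\ge3$, the map $\tau$ is the identity. Put $q_j=z_j^{-1}qz_j$. On $z_jU$, the value of $\alpha_q$ is then $x_j$ raised to the cocycle $z_jq_j\omega$.

If some $q_j\notin L$, let $k_q$ be the loop $z_j\mu_{q_j}$, based by any path. By \eqref{eq:mu}, $\varphi_q(k_q)=1$ and $\varphi_1(k_q)$ is conjugate to $x_j^m$ with $1\le m\le n$. Again Lemma~\ref{lem:labels} applies.

There remains the case where every $q_j$ lies in $L$. Write $q_j\omega=\varepsilon_j\omega+\delta u_{q_j}$ with $\varepsilon_j=\pm1$. Let $\varepsilon$ be the automorphism $x_j\mapsto x_j^{\varepsilon_j}$ of $F$. For $v\in Q$ put $\xi(v)=\prod_jx_j^{u_{q_j}(z_j^{-1}v)}$. For an edge $e$ from $v$ to $v'$ we have
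\[
\alpha_q(e)=\xi(v)^{-1}\,\varepsilon(\alpha_1(e))\,\xi(v').
\]
Indeed, all the terms are powers of $x_j$ if $e\subset z_jU$, and all are trivial if $e$ lies in no $z_jU$. Since $\xi(1)=1$, it follows that $\varphi_q=\varepsilon\circ\varphi_1$.

By Lemma~\ref{lem:positions}(2), each residue class $a$ contains an index $j(a)$ with $\varepsilon_{j(a)}=-1$. Choose $k_q$ with $\varphi_1(k_q)=x_{j(1)}^{-1}x_{j(2)}^{-1}x_{j(4)}$. Then
\[
\pi\varphi_q(k_q)=f_1f_2f_4^{-1}=1,\qquad \pi\varphi_1(k_q)=f_1^{-1}f_2^{-1}f_1f_2,
\]
as required.
\end{proof}

Let $\theta_P:\Gamma\to P\wr Q$ be the composite of $\theta$ with the map induced by $\pi$. Write $P_v$ for the copy of $P$ at the coordinate $v\in Q$.

\begin{lemma}\label{lem:isolate}
There is a finitely generated subgroup $K_1\le K$ such that $P_1\le\theta_P(K_1)$ for every $h\ge n+3$.
\end{lemma}

\begin{proof}
Choose a finitely generated $K_0\le K$ with $\varphi_1(K_0)=F$. Only finitely many $q\ne1$ have $\varphi_q(K_0)\ne1$; call them $q_1,\ldots,q_t$. Put $K_1=\langle K_0,k_{q_1},\ldots,k_{q_t}\rangle$.

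Let $A_i$ be the subgroup of $\theta_P(K_1)$ on which the coordinate $q_i$ is trivial. Its projection to $P_1$ is normal, and hence is all of $P_1$ by Lemma~\ref{lem:separate}. Set $H_0=\theta_P(K_0)$ and $H_i=[H_{i-1},A_i]$. Each $H_i$ projects onto $P_1$, because $P$ is perfect. All other coordinates of $H_t$ are trivial. Thus $H_t=P_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Normalize as in Lemma~\ref{lem:normalize}, so that $\bar\gamma\ne1$ for $\gamma\in E$. Let $V\subset Q$ be a finite set containing $1$ and the supports of the elements $\theta(x)$, $x\in\mathcal X$. For $v\in V$ choose $\gamma_v\in\Gamma$ with image $v$. Let $\mathcal E$ be a finite set containing $\mathcal X$, $E$, and generators of each group $\gamma_vK_1\gamma_v^{-1}$. Let $D\supseteq V$ be a finite set containing $\bar\gamma$ and the support of $\theta(\gamma)$ for every $\gamma\in\mathcal E$.

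For a finite symmetric set $B\subset Q$, put
\[
\mathcal W_B=(F*Q)\big/\bigl\langle\!\bigl\langle\,[F,bFb^{-1}]:b\in B\setminus\{1\}\,\bigr\rangle\!\bigr\rangle .
\]
The direct limit of these groups is $F\wr Q$. Since $\Gamma$ is finitely presented, $\theta$ lifts to a homomorphism $\tilde\theta:\Gamma\to\mathcal W_B$ when $B$ is large. Enlarging $B$, we may assume that $D^{-1}D\subseteq B$ and that
\begin{equation}\label{eq:lift}
\tilde\theta(\gamma)=\Bigl(\prod_{v\in D}v\,\alpha_v(p_\gamma)\,v^{-1}\Bigr)\bar\gamma\qquad(\gamma\in\mathcal E).
\end{equation}
None of these choices involves $h$.

As $Q$ is infinite and residually finite, it has a finite quotient $\overline Q$ into which $B$ injects and with $|\overline Q|>3|B|$. Apply Lemma~\ref{lem:surface} to $\overline Q$ and the image of $B$, taking $g$ so large that $S$ has genus $h\ge n+3$. Put $P=\MCG(S)$. Let $Q$ act on $\Sigma_g$ through $\overline Q$, and send each $x_j$ to a diffeomorphism supported in $S$ that represents $\pi(x_j)$. By Lemma~\ref{lem:surface}(1), this defines a homomorphism $\mathcal W_B\to\Diff^+(\Sigma_g)$. Composing with $\tilde\theta$ and passing to isotopy classes gives $\Phi:\Gamma\to\MCG(\Sigma_g)$.

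The subsurfaces $vS$, $v\in D$, are pairwise disjoint, so they define a homomorphism $\prod_{v\in D}P_v\to\MCG(\Sigma_g)$. By \eqref{eq:lift}, the restriction of $\Phi$ to $\gamma_vK_1\gamma_v^{-1}$ is $\theta_P$ followed by this homomorphism. Lemma~\ref{lem:isolate} gives
\[
\theta_P(\gamma_vK_1\gamma_v^{-1})\supseteq\theta_P(\gamma_v)P_1\theta_P(\gamma_v)^{-1}=P_v .
\]
Thus $\Phi(\Gamma)$ contains the image of $\MCG(vS)$ for every $v\in V$. By \eqref{eq:lift} and the choice of $V$, it then contains the mapping class of $\bar x$ for each $x\in\mathcal X$, and hence the image of $\overline Q$. Lemma~\ref{lem:surface}(2) shows that $\Phi$ is onto.

For $\gamma\in E$, equation \eqref{eq:lift} shows that $\Phi(\gamma)$ carries $S$ to the disjoint subsurface $\bar\gamma S$. It therefore acts nontrivially on homology.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deficiency}]
The group $\Gamma$ maps onto $Q=\Z=\langle t\rangle$. Counting generators and relators shows that the finitely supported $1$-cocycles on $Y$ form a $\Z[t^{\pm1}]$-module of rank at least two. If such a cocycle is a coboundary $\delta u$, then $u$ is constant near each end of $Y$, so $(t-1)u$ is finitely supported. Since the finitely supported functions have rank one, these coboundaries form a submodule of rank at most one. Theorem~\ref{thm:criterion} therefore applies.

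The group $\overline Q$ is cyclic, say of order $m$. For each $j\ge1$ it acts on a cyclic cover of the sphere with $2j+2$ totally ramified points, which has genus $j(m-1)$. These genera represent every residue modulo $m$, so all large $g$ are obtained.
\end{proof}

\section{The one-ended quotient}

Let $\Gamma$ be as in Theorem~\ref{thm:main}. We construct a quotient satisfying \eqref{eq:H1}. The first step is to improve the homomorphism of Lemma~\ref{lem:HW}. We identify $\Gamma_0$ with its image.

\begin{lemma}\label{lem:irreducible}
There are a finite graph $\Lambda$, a homomorphism $\iota:\Gamma\to C_\Lambda\rtimes\Aut(\Lambda)$, and a finite-index normal subgroup $\Gamma_0$ mapped injectively into $C_\Lambda$, such that $C_\Lambda$ is infinite and irreducible and $\Pc(\Gamma_0)=C_\Lambda$.
\end{lemma}

\begin{proof}
Start with Lemma~\ref{lem:HW}. Shrink $\Gamma_0$, keeping it normal and of finite index, until $\Pc(\Gamma_0)$ is minimal. After conjugating $\iota$, we have $\Pc(\Gamma_0)=C_\Delta$ for some $\Delta\subseteq\Lambda$. This subgroup is infinite and is normalized by $\iota(\Gamma)$. Passing to the abelianization of $C_\Lambda$ shows that the image of $\Gamma$ in $\Aut(\Lambda)$ preserves $\Delta$. The retraction $C_\Lambda\to C_\Delta$ thus induces a homomorphism $\Gamma\to C_\Delta\rtimes\Aut(\Delta)$ that agrees with $\iota$ on $\Gamma_0$. It remains to prove that $\Delta$ is not a join.

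Suppose that $\Delta=\Delta_1*\Delta_2$ with both parts nonempty. By minimality, $\Gamma_0$ has infinite image in each $C_{\Delta_i}$. The nearest-point projection of $X'$ to $\mathcal D_\Delta=\mathcal D_{\Delta_1}\times\mathcal D_{\Delta_2}$ is a convex $\Gamma_0$-invariant subcomplex. Hence it is a product $X_1\times X_2$, and both factors are unbounded. In case (b), $\Gamma_0$ acts properly and cocompactly on this product, contrary to Lemma~\ref{lem:nonproduct}.

In case (a), choose a hyperplane $H_i$ dual to an edge of $X_i$ for $i=1,2$. Then $H_1$ crosses every $\Gamma_0$-translate of $H_2$. All these hyperplanes meet $X'$, so by convexity the crossings occur in $X'$. Let $\beta_1,\beta_2$ be unit roots of the corresponding reflections of $\Gamma$. For each $\gamma\in\Gamma_0$, the reflections in $\beta_1$ and $\gamma\beta_2$ generate a finite group. The orders of finite subgroups of $\Gamma$ are bounded, so the Tits product $\langle\beta_1,\gamma\beta_2\rangle$ takes finitely many values.

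Work modulo the radical of the form. By Lemma~\ref{lem:nonproduct}, the function $\gamma\mapsto\langle\beta_1,\gamma\beta_2\rangle$ is constant on the identity component of the orthogonal group. But the orbit of $\beta_2$ under that component is open in the nondegenerate quadric $\langle v,v\rangle=1$, in a space of dimension at least three. It lies in no affine hyperplane, a contradiction.
\end{proof}

From now on $C=C_\Lambda$ is as in Lemma~\ref{lem:irreducible}, and $|x|$ denotes word length in $C$. Call $u$ a \emph{factor} of $x$ if $x=aub$ with $|x|=|a|+|u|+|b|$. Define
\[
\|x\|=\max\bigl\{|u|: u\text{ is a factor of }x\text{ and }u\in C_\Delta\text{ for some }\Delta\subsetneq\Lambda\bigr\}.
\]
Recall that any two reduced words for an element of $C$ differ by interchanges of commuting letters.

\begin{lemma}\label{lem:norm}
One has $\|xy\|\le\|x\|+\|y\|$ for all $x,y\in C$. If $w$ lies in no proper parabolic subgroup, then $w$ has infinite order and the numbers $\|w^k\|$, $k\in\Z$, are bounded.
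\end{lemma}

\begin{proof}
We may write $x=ac$, $y=c^{-1}b$ and $xy=ab$ with all three products reduced. In a factor of $ab$, the letters coming from $a$ spell a factor of $a$, and those coming from $b$ spell a factor of $b$. This proves the inequality.

For the second assertion we may therefore assume that $w$ is shortest in its conjugacy class. A reduced word for $w$ contains every generator, and each generator fails to commute with some other. It follows that the concatenation of $k$ copies of this word is reduced. The complement graph of $\Lambda$ is connected. Following a path in it, one copy at a time, shows that every letter of the $i$th copy precedes every letter of the $j$th copy, in every reduced word for $w^k$, whenever $j\ge i+|\Lambda|$. A factor that meets two copies whose indices differ by at least $2|\Lambda|$ thus contains an entire copy. Hence $\|w^k\|\le2|\Lambda|\,|w|$.
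\end{proof}

\begin{lemma}\label{lem:Magnus}
For every $m\ge1$ there is an $\Aut(\Lambda)$-invariant normal subgroup $J_m$ of $C$ such that $C/J_m$ is residually finite, every proper parabolic subgroup has finite image in $C/J_m$, and $J_m$ contains no $x\ne1$ with $\|x\|<m$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the nil-Coxeter algebra of $C$ over $\F_2$. It has a basis $\{e_x:x\in C\}$, where $e_xe_y=e_{xy}$ if $|xy|=|x|+|y|$, and $e_xe_y=0$ otherwise. It is graded by word length. The assignment $v\mapsto1+e_v$, $v\in\Lambda$, defines a homomorphism $C\to\mathcal A^\times$. It sends $x$ to $e_x$ plus terms of lower degree.

The elements $e_x$ with $\|x\|\ge m$ span an $\Aut(\Lambda)$-invariant graded ideal $I_m$. Let $J_m$ be the kernel of $C\to(\mathcal A/I_m)^\times$. Truncation by degree shows that $C/J_m$ is residually finite. For $\Delta\subsetneq\Lambda$, the image of $C_\Delta$ lies in the span of the $e_x$ with $|x|<m$, which is finite. If $x\ne1$ and $\|x\|<m$, the leading term $e_x$ survives, so $x\notin J_m$.
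\end{proof}

We also need two facts about actions on trees. Suppose that a group $G_1$ acts on a tree without inversions, and fix a vertex $o$ and an oriented edge $e$. Counting with sign the edges of the orbit $G_1e$ on the path from $o$ to $\gamma o$ defines a homomorphism $\psi_e:G_1\to\Z$.

\begin{lemma}\label{lem:tree}
Let $G$ act on a tree $T$ without inversions and with separable edge stabilizers, and let $w\in G$ be hyperbolic. There are a finite-index subgroup $G_1$ and an edge $e$ such that $\psi_e:G_1\to\Z$ is nonzero on a power of $w$.
\end{lemma}

\begin{proof}
Consider two consecutive edges of the axis of $w$, oriented away from their common vertex. By separability, they lie in different orbits of some finite-index normal subgroup. There are finitely many such pairs modulo $\langle w\rangle$, so one normal subgroup $G_2$ works for all of them. The axis then projects to a path without backtracking in $T/G_2$. Hence a power of $w$ has nontrivial image under the epimorphism $G_2\to\pi_1(T/G_2)$.

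By M.~Hall's theorem, this loop lifts to a homologically nontrivial loop in a finite cover of the graph. That cover is $T/G_1$ for a finite-index subgroup $G_1\le G_2$. Take $e$ over an edge with nonzero coefficient in the lifted loop.
\end{proof}

\begin{lemma}\label{lem:one-end}
Let $G$ be finitely generated, residually finite and not virtually cyclic. Let $G_0$ be a finite-index subgroup, and let $N_1,\ldots,N_k$ be infinite normal subgroups. Then $G$ has a one-ended residually finite quotient whose kernel lies in $G_0$ and in which every $N_i$ has infinite image.
\end{lemma}

\begin{proof}
We may assume that $G$ has infinitely many ends. By Stallings' theorem, it acts minimally on a tree, with no fixed vertex or end and with finite edge stabilizers. These stabilizers are separable. Every infinite normal subgroup contains a hyperbolic element. Otherwise it would fix either a unique end, which $G$ would then fix, or a vertex, and then the whole tree by minimality.

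Apply Lemma~\ref{lem:tree} to a hyperbolic element $w_i$ of each $N_i$. Apply it also to obtain a finite-index normal subgroup $G'$ with a nonzero homomorphism to $\Z$. The group $[G',G']$ is infinite, since $G$ is not virtually abelian. Applying the lemma once more, to a hyperbolic element of $[G',G']$, gives a second homomorphism from a finite-index subgroup to $\Z$, independent of the first.

Let $G_2\le G_0$ be a finite-index normal subgroup of $G$ on which all these homomorphisms are defined. Then $G/[G_2,G_2]$ is virtually $\Z^d$ with $d\ge2$, and every $w_i$ has infinite order in it.
\end{proof}

\begin{lemma}\label{lem:quotient}
Let $N_1,\ldots,N_k$ be infinite normal subgroups of $\Gamma$. Then $\Gamma$ has a one-ended residually finite quotient $Q$ such that $H^1(\Gamma;\Z Q)\ne0$ and every $N_i$ has infinite image in $Q$.
\end{lemma}

\begin{proof}
The parabolic subgroup $\Pc(N_i\cap\Gamma_0)$ is nontrivial and is normalized by $\Gamma_0$. Its normalizer is parabolic by Lemma~\ref{lem:parabolic}, and so equals $C$. Irreducibility then gives $\Pc(N_i\cap\Gamma_0)=C$. By the same lemma, there are $w_i\in N_i\cap\Gamma_0$ and $w\in\Gamma_0$ that lie in no proper parabolic subgroup.

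Some conjugate $w'=xwx^{-1}$ with $x\in\Gamma_0$ has no nontrivial power in common with $w$. If not, each generator of $\Gamma_0$ would conjugate some $w^a$, $a\ne0$, to some $w^b$, and stable word length in $C$ forces $b=\pm a$. A nontrivial power of $w$ would then be central in a subgroup of index at most two in $\Gamma_0$, contrary to Lemma~\ref{lem:nonproduct}. By Lemma~\ref{lem:norm}, there is $m$ such that
\[
\|w^aw'^{\,b}\|<m,\qquad\|w_i^a\|<m\qquad(a,b\in\Z,\ 1\le i\le k).
\]
By Lemma~\ref{lem:Magnus}, the images of $w$, $w'$ and the $w_i$ in $C/J_m$ have infinite order, and those of $w$ and $w'$ have no nontrivial common power.

Fix $v\in\Lambda$, and let $T$ be the Bass--Serre tree of the splitting
\[
C=C_{\Lambda\setminus\{v\}}*_{C_{\operatorname{lk}v}}C_{\operatorname{st}v}.
\]
Both vertex groups are proper parabolic subgroups, so $w$ is hyperbolic on $T$. The edge groups are retracts of the residually finite group $C$, and hence are separable. Lemma~\ref{lem:tree} gives a finite-index subgroup $\Gamma_1\le\Gamma_0$ and an edge $e$ with $\psi_e:\Gamma_1\to\Z$ nonzero. Let $\Gamma_2$ be the normal core of $\Gamma_1$ in $\Gamma$, and let $G$ be the image of $\Gamma$ in
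\[
\bigl((C/J_m)\rtimes\Aut(\Lambda)\bigr)\times\Gamma/\Gamma_2 .
\]
The group $G$ is residually finite and not virtually cyclic, and each $N_i$ has infinite image in it. Lemma~\ref{lem:one-end} gives a one-ended residually finite quotient $Q=\Gamma/K$ of $G$, with $K\le\Gamma_1$, in which each $N_i$ still has infinite image. The stabilizer of $e$ in $\Gamma_1$ lies in a proper parabolic subgroup of $C$. Its image in $Q$ is therefore finite, say of order $\ell$.

Put $Q_1=\Gamma_1/K$. For $\gamma\in\Gamma_1$ and $q\in Q_1$, let $c_q(\gamma)$ count with sign the edges of the $K$-orbit $qKe$ on the path from $o$ to $\gamma o$. Each $K$-orbit in $\Gamma_1e$ arises from exactly $\ell$ elements $q$. Thus
\[
c(\gamma)=\sum_{q\in Q_1}c_q(\gamma)\,q
\]
is a finite sum, and concatenating paths shows that $c:\Gamma_1\to\Z Q_1$ is a cocycle. Its augmentation is $\ell\psi_e\ne0$, whereas a coboundary has augmentation zero. Since $\Gamma_1$ has finite index, Shapiro's lemma gives
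\[
H^1(\Gamma;\Z Q)\cong H^1(\Gamma_1;\Z Q_1)\ne0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $\Gamma$ is finitely presented. If it has no nontrivial finite normal subgroup, let $E$ consist of the elements $a^{-1}b$ with $a\ne b$ in the prescribed finite set. Otherwise let $E$ be empty. Apply Lemma~\ref{lem:quotient} to the normal closures of the elements of $E$. The resulting quotient $Q$ satisfies \eqref{eq:H1}, and no element of $E$ maps into a finite normal subgroup of $Q$. So Theorem~\ref{thm:criterion} applies to $E$.

If $\overline Q$ is generated by $d\ge2$ elements, it is a quotient of $\pi_1(\Sigma_d)$, and therefore acts freely on a surface of genus $g_0=1+(d-1)|\overline Q|$. The theorem follows with $N=|\overline Q|$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:Coxeter} and~\ref{cor:hyperbolic}]
A Coxeter group that is not virtually abelian maps onto an irreducible factor that is neither finite nor affine, so case (a) applies. Conversely, $\MCG(\Sigma_g)$ is not virtually abelian. To obtain the exact orders, make $\Phi$ injective on the generators, the identity and the finite dihedral subgroups $\langle s_i,s_j\rangle$.

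A non-elementary cubulated hyperbolic group satisfies (b) by Agol's theorem \cite{Agol}. Closed hyperbolic $3$-manifold groups are cubulated, by the work of Kahn--Markovic and Bergeron--Wise \cite{BW}. The lift of $\Phi$ to $\Diff^+(\Sigma_g)$ defines the flat bundle.
\end{proof}

\section*{Declaration on the use of AI}
The arguments and the text of this manuscript were produced by an AI system.

\end{document}
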